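\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\newtheorem{construction}[subsection]{Construction}
\newtheorem{question}[subsection]{Question}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\HL}{\mathrm{HH}^{\log}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Pg}{\mathrm{Perf}^{\mathrm{gr}}}
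\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\op}{\mathrm{op}}

\title{Hodge-to-de Rham degeneration for associative log rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a logarithmic form of the Kontsevich--Soibelman degeneration conjecture. Following van der Horst and Lundemo, we describe a log structure on an associative algebra by a crossed module, and we call the algebra log smooth if it is perfect over its log enveloping algebra. In characteristic zero, we show that the circle acts trivially on the log Hochschild homology of a log smooth and proper algebra, under a generation hypothesis which is automatic for schemes. The base may be a log point. We deduce that log Hochschild homology is free in semistable families. These are noncommutative versions of theorems of Deligne and Steenbrink. The main tool is a simplicial resolution, graded by the nerve of the crossed module, which exhibits log Hochschild homology as the Hochschild homology of a localizing motive.
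\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a smooth and proper dg algebra over a field $k$ of characteristic zero. Kontsevich and Soibelman \cite[Conjecture 9.1.2]{KS09} conjectured that its Hodge-to-de Rham spectral sequence degenerates, or equivalently that the circle acts trivially on $\HH(A/k)$. This was proved by Kaledin \cite{Kal17}. Mathew \cite{Mat20} gave a second proof, which also covers smooth and proper families. Efimov \cite{Efi20} disproved Kontsevich's proposed extensions to algebras that are only smooth or only proper.

In algebraic geometry, open and singular spaces are brought back into Hodge theory by log structures. Degeneration holds for normal crossings pairs \cite{Del71} and for the special fiber of a semistable degeneration, and the log Hodge numbers of that fiber are the Hodge numbers of the generic fiber \cite{Ste76, KN94}. See \cite{IKN05, FFR21, FZ26} for more general results. All of these concern commutative spaces. So do the logarithmic Hochschild theories of \cite{Ols24, HHL26, GHH26} and the category of Vaintrob \cite{Vai17}, for which degeneration is inherited from geometry. On the noncommutative side, the monodromy theorem of \cite{PVV18} concerns the smooth locus of a family, and does not involve a singular fiber. This leaves the following open:

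\begin{question}\label{q:main}
Does the Hodge-to-de Rham spectral sequence degenerate for a noncommutative space which is log smooth and proper, over a field or over a log point? Are the Hochschild numbers constant in a noncommutative semistable degeneration?
\end{question}

We have not seen this printed as a conjecture, perhaps because its formulation needs a log diagonal for noncommutative rings. Van der Horst and Lundemo \cite{HL26} have now supplied one. They replace the monoid of a log ring by a crossed module $\varphi\colon M\to G$. The group $G$ acts on the ring $A$, and the structure map $\alpha\colon M\to A$ satisfies the Peiffer identity $\alpha(m)a=(\varphi(m).a)\alpha(m)$. From this they build a log enveloping algebra, which they use to classify square-zero extensions. We use it to answer both parts of Question \ref{q:main} affirmatively, under one additional hypothesis that we call tameness.

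We take $G$ abelian and acting trivially on $M$. The Peiffer identity then makes the skew group ring $A\rtimes G$ a graded $k[M]$-algebra (Lemma \ref{lem:peiffer}). In proper examples $G$ acts by bimodules rather than by automorphisms, so we allow all graded algebras:

\begin{definition}\label{def:logalg}
Let $\varphi\colon M\to G$ be a homomorphism from a commutative monoid to an abelian group, and let $J\subset M$ be an ideal. Grade $R=k[M]/J$ by $\deg t^m=\varphi(m)$. A \emph{log algebra} over $R$ is a $G$-graded dg $R$-algebra $E$. Its \emph{log enveloping algebra} is the graded algebra $E^e=E\otimes_RE^{\op}$, and $E$ is \emph{log smooth} if it is a compact graded $E^e$-module. Its \emph{log Hochschild homology} is the degree zero part
\[\HL(E)=\HH(E/R)_0,\]
with its circle action. We use the same terms over any $G$-graded commutative ring.
\end{definition}

It matters that, as in \cite{HL26}, the group $G$ need not be $M^{\rm gp}$. For $M=\NN^r$, the choice $G=\ZZ^r$, $J=\emptyset$ describes a normal crossings pair. The choice $G=\ZZ^r/\ZZ(1,\dots,1)$, $J=(t_1\cdots t_r)$ describes a semistable fiber over the log point.

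\subsection{Degeneration}
Properness and tameness are defined in Definition \ref{def:proper}. The first asks for finite-dimensional morphism complexes. The second asks that all twists of $E$ can be built from finitely many of them with a bounded number of cones, on each stratum. It holds for skew group rings and for schemes. We do not know whether it can be omitted.

\begin{theorem}\label{thm:deg}
Let $M$ be a toric monoid and $J\subset M$ a radical ideal. Let $E$ be a log smooth, proper and tame log algebra over $k[M]/J$. Then $\HL(E)$ has finite-dimensional homology and its circle action is trivial. In particular, the spectral sequence
\[\HL_*(E)[u^{\pm1}]\Longrightarrow\pi_*\HL(E)^{tS^1}\]
degenerates.
\end{theorem}

For $M=G=0$ this is Kaledin's theorem, which we use in the form given by Mathew. Example \ref{ex:schemes} explains how it recovers the theorems of Deligne and Steenbrink for simple normal crossings.

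\subsection{Semistable families}\label{subsec:families}
Let $M=\NN^r$. Let $x_1,\dots,x_s\in k[t_1,\dots,t_r]$ be the products of the variables in $s$ pairwise disjoint nonempty sets, and assume that each $x_j$ has degree $0\in G$. Let $\Lambda$ be the quotient of $k[[x_1,\dots,x_s]]$ by a proper monomial ideal, possibly zero, and put $R_\Lambda=k[M]\otimes_{k[x_1,\dots,x_s]}\Lambda$.

\begin{theorem}\label{thm:family}
Let $E$ be a log smooth algebra over $R_\Lambda$ such that every $E_g$ is perfect over $\Lambda$, and such that the closed fiber $E\otimes_\Lambda k$ is proper and tame. Then $\HL_*(E)$ is a finitely generated free $\Lambda$-module, and the $\Lambda$-linear circle action on $\HL(E)$ is trivial.
\end{theorem}

\begin{corollary}\label{cor:numbers}
In Theorem \ref{thm:family}, let $\Lambda=k[[x]]$ with $x=t_1\cdots t_r$, and let $G=\ZZ^r/\ZZ(1,\dots,1)$. Then the generic fiber $A_\eta=E_0[1/x]$ is smooth and proper over $k((x))$, and for all $i$
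\[\dim_{k((x))}\HH_i\bigl(A_\eta/k((x))\bigr)=\dim_k\HL_i(E\otimes_\Lambda k).\]
\end{corollary}

\subsection{Log Hochschild homology as a motive}
The known proofs do not carry over directly. A log smooth and proper algebra is usually not smooth over $k$ when $J\neq\emptyset$, and it is usually not proper over $R$. So the dualizability arguments that allow reduction modulo $p$ do not apply to it. One can filter $\HL(E)$ by strata, but triviality of a circle action is not stable under extensions, and we have no theory of weights to control them. Instead we lift all extensions at once to the category $\Mot_k$ of localizing motives.

\begin{theorem}\label{thm:motive}
Let $J\subset M$ be a radical ideal and $E$ a log algebra over $k[M]/J$. There is a motive $\WW(E)\in\Mot_k$, functorial in $E$, with an $S^1$-equivariant equivalence
\[\HH(\WW(E)/k)\simeq\HL(E).\]
If $M$ is free and $E$ is log smooth, proper and tame, then $\WW(E)$ lies in the localizing subcategory generated by smooth and proper dg categories.
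\end{theorem}

For $J=\emptyset$, the motive is built from the simplicial algebra $E\otimes_{k[M]}k[M^{\bullet+1}]$, graded by the nerve of the crossed module $M^{\rm gp}\to G$. The closest precedents are Vaintrob's category for toroidal pairs \cite{Vai17} and Lundemo's categorical realization of log $\THH$ for a log structure with one generator \cite{Lun26}. The latter rests on a residue sequence. For a single smooth divisor, such a sequence together with \cite{Mat20} should also give Theorem \ref{thm:deg}. The main new case is that of a log point.

We borrow several other ideas. Treating log geometry as geometry relative to a toric stack is due to Olsson \cite{Ols03, Ols24}. The stacks underlying $k[\NN^{n+1}]$ appear in Li's expanded degenerations \cite{Li01}, and Lemma \ref{lem:windows} is an instance of the window method of \cite{Hal15, BFK19}. The proof of Theorem \ref{thm:family} combines Goodwillie's vanishing of periodic cyclic homology in positive weights \cite{Goo85} with Deligne's length count \cite{Del68}, as Mathew does for smooth families.

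\subsection{Outline}
Section \ref{sec:logalg} relates log algebras to \cite{HL26} and studies their strata. Section \ref{sec:motives} recalls what we need about motives, and Section \ref{sec:nerve} constructs $\WW(E)$. In Section \ref{sec:free} we finish the proof of Theorem \ref{thm:motive}, which gives Theorem \ref{thm:deg} for free monoids. Toric monoids are treated in Section \ref{sec:toric} and families in Section \ref{sec:families}.

\subsection{Conventions}
The field $k$ has characteristic zero. Complexes are $\ZZ$-graded and unbounded, and $\pi_*$ denotes homology. The word ``degree'' always refers to the grading by $G$. We replace dg $R$-algebras by K-flat models, so that tensor products are derived. Limits and colimits are homotopy limits and colimits.

Monoids are commutative, finitely generated and integral, and we write $V=M^{\rm gp}$. A monoid is \emph{toric} if it is saturated and sharp. Ideals of monoids are proper and may be empty.

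For a graded dg algebra $B$, we write $\Pg(B)$ for the compact graded modules. They are generated by the twists $B(g)$. We write $\langle P\rangle_N$ for the objects obtained from $P$ by finite sums, shifts, retracts and at most $N-1$ cones \cite{BV03}.

\section{Log algebras and their strata}\label{sec:logalg}

We first compare Definition \ref{def:logalg} with \cite{HL26}. We then show that, for free monoids, our hypotheses force the strata to be smooth and proper.

\subsection{Pre-log rings as graded algebras}
Let $G$ act on an ordinary $k$-algebra $A$, and let $\alpha\colon M\to(A,\cdot)$ be a homomorphism with $G$-invariant values that satisfies the Peiffer identity. This is a pre-log ring in the sense of \cite{HL26}. A \emph{log bimodule} is an $A$-bimodule $N$ with a compatible $G$-action such that $\alpha(m)n=(\varphi(m)n)\alpha(m)$. Log bimodules are the modules over the log enveloping algebra $(A,M)^e$ \cite[Section 4]{HL26}, which we form over $k$.

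\begin{lemma}\label{lem:peiffer}
Let $E=\bigoplus_gAu_g$ be the skew group ring, with $u_g$ in degree $-g$. Then $t^m\mapsto u_{\varphi(m)}^{-1}\alpha(m)$ makes $E$ a graded $k[M]$-algebra. The functor $N\mapsto N_0$ is an equivalence from graded modules over the underived tensor product $E\otimes_{k[M]}E^{\op}$ to log bimodules.
\end{lemma}

\begin{proof}
The element $u_{\varphi(m)}^{-1}\alpha(m)$ commutes with $A$ by the Peiffer identity, and with every $u_g$ by invariance. A graded $E$-bimodule $N$ is determined by the $A$-bimodule $N_0$ and the action $gn=u_gnu_g^{-1}$. The equation $t^mn=nt^m$ then becomes $\alpha(m)n=(\varphi(m)n)\alpha(m)$.
\end{proof}

Suppose that $E$ is flat over $k[M]$. Then log smoothness says that $A$ is perfect over $(A,M)^e$, and $\HL_*(E)=\mathrm{Tor}_*^{(A,M)^e}(A,A)$. For commutative $A$ with trivial action of $G=M^{\rm gp}$, this is the log Hochschild homology of Rognes \cite{Rog09}.

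\subsection{Strata}
If $F$ is a face of $M$, then $k[F]$ is the quotient of $k[M]$ by the monomials outside $F$. It is an $R$-algebra when $F\cap J=\emptyset$. In that case we call $E|_F=E\otimes_Rk[F]$ a \emph{stratum} of $E$.

\begin{definition}\label{def:proper}
A log algebra $E$ is \emph{proper} if $\dim_k\pi_*(B_g)<\infty$ for every stratum $B$ and every $g\in G$. It is \emph{tame} if for every stratum $B$ there are a finite sum $P$ of twists of $B$ and an integer $N$ such that $B(g)\in\langle P\rangle_N$ for all $g$.
\end{definition}

Skew group rings are tame, since all their twists are isomorphic. Tameness is unchanged if infinite sums are allowed in $\langle P\rangle_N$, because the $B(g)$ are compact \cite[Proposition 2.2.4]{BV03}.

\begin{lemma}\label{lem:finite}
\begin{enumerate}
\item If $E$ is log smooth, then $\HL(E)$ lies in the thick subcategory of $D(R_0)$ generated by the $E_g$.
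\item Let $M$ be toric and $E$ proper. For every finitely generated $V$-graded $R$-module $N$, each $(E\otimes_RN)_g$ has finite-dimensional homology.
\end{enumerate}
\end{lemma}

\begin{proof}
The exact functor $(E\otimes_{E^e}-)_0$ sends $E^e(g)$ to $E_g$ and $E$ to $\HL(E)$. This gives (1). For (2), note that $N$ has a finite filtration by twists of the modules $k[F]$ with $F\cap J=\emptyset$.
\end{proof}

\begin{example}[Log schemes]\label{ex:schemes}
Let $G$ be free of finite rank, with dual torus $T$. Let $X$ be a proper scheme with a smooth map to $[\Spec R/T]$. This is a $T$-torsor $\widetilde X\to X$ with a smooth equivariant map $\widetilde X\to\Spec R$. Choose a compact generator $P$ of $D_{\rm qc}(X)$, and let $E$ be the derived endomorphism algebra of its pullback to $\widetilde X$. Graded $E$-modules are then complexes on $X$.

The algebra $E$ is proper because its strata come from closed subschemes of $X$. It is log smooth because the diagonal of $\widetilde X$ over $R$ is a regular immersion. To see that it is tame, resolve the twists of $P$ by \v{C}ech complexes for one finite affine cover that trivializes $\widetilde X$. The terms do not depend on the twist, and by Neeman's theorem \cite{Nee21} they are built from sums of shifts of $P$ with finitely many cones. The same applies to each stratum.

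By the Hochschild--Kostant--Rosenberg theorem, $\HL(E)$ is computed by the $T$-invariant de Rham complex of $\widetilde X$ over $R$. For the two choices of $(G,J)$ following Definition \ref{def:logalg}, this is the log de Rham complex of a simple normal crossings pair and of a strictly semistable log scheme over the log point, respectively \cite{Ols03}.
\end{example}

\begin{example}[A noncommutative pair]\label{ex:sklyanin}
Let $S$ be a three-dimensional Sklyanin algebra, with its central cubic element $t$ and its smooth elliptic curve $C$ \cite{ATV90}. Put $E=\bigoplus_n\mathrm{RHom}_{\mathrm{qgr}\,S}(S,S(n))$. This is a log algebra for $\varphi\colon\NN\to\ZZ$, $1\mapsto3$. Its two strata give the smooth and proper categories $D^b(\mathrm{qgr}\,S)$ and $D^b(C)$, so Theorem \ref{thm:free} below applies to it.
\end{example}

\begin{proposition}\label{prop:strata}
Let $M$ be free, and let $E$ be log smooth, proper and tame. Then $\Pg(B)$ is smooth and proper over $k$ for every stratum $B$.
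\end{proposition}

\begin{proof}
Write $B=E|_F$ and $S=k[F]$. Replacing $B$ by the graded endomorphism algebra of $P$, we may assume that $P=B$ in Definition \ref{def:proper}. Then $\Pg(B)=\Perf(A)$ with $A=B_0$, and $A$ is proper. It remains to show that $A$ is perfect over $A\otimes_kA^{\op}$.

By base change, $B$ is a compact graded module over $B\otimes_SB^{\op}$. Since $S$ is a polynomial ring, the Koszul complex shows that $B$ is also compact over $B\otimes_kB^{\op}$. Taking degree zero parts, we find that $A$ lies in the thick subcategory generated by the bimodules
\begin{equation}\label{eq:sums}
\bigoplus_{h\in G}B_h\otimes_kB_{g-h},\qquad g\in G.
\end{equation}
By tameness, $B_h\in\langle A\rangle_N$ as a right module. Applying $\Hom_B(-,B)$ to the twists gives the same statement for left modules. Hence every summand in \eqref{eq:sums} lies in $\langle A\otimes_kA^{\op}\rangle_{N^2}$.

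We conclude with the usual ghost argument. A map is a \emph{ghost} if it is zero on homology. Say that a bimodule has \emph{length} at most $n$ if every composite of $n$ ghosts out of it vanishes. Free bimodules have length at most $1$. Length is subadditive in cofiber sequences, and a bound on length passes to retracts and to arbitrary sums. So the bimodules \eqref{eq:sums} have finite length, and $A$ has finite length $n$.

Put $Y_0=A$. Let $Y_{i+1}$ be the cone of a map to $Y_i$ from a finitely generated free bimodule that is surjective on homology. Such a map exists because, by induction, $\pi_*Y_i$ is finite-dimensional. The maps $Y_i\to Y_{i+1}$ are ghosts, so $A\to Y_n$ is zero. Thus $A$ is a retract of the fiber of this map, which is perfect.
\end{proof}

\section{Motives and formality}\label{sec:motives}

This section extends Mathew's theorem to a class of motives that is closed under colimits. It also shows that the degree zero part of Hochschild homology comes from a motive.

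\subsection{Formal circle actions}
Call $Y\in D(k)^{BS^1}$ \emph{formal} if $\pi_*Y^{hS^1}\to\pi_*Y$ is surjective. Lifting a basis shows that this is equivalent to triviality of the action. Formal objects are closed under retracts and filtered colimits. If $\pi_*Y$ is finite-dimensional, the Tate spectral sequence gives
\begin{equation}\label{eq:count}
\tau(Y):=\dim_k\pi_0Y^{tS^1}+\dim_k\pi_1Y^{tS^1}\ \le\ h(Y):=\dim_k\pi_*Y,
\end{equation}
with equality if and only if $Y$ is formal.

\subsection{Localizing motives}
For a commutative ring $k_0$, let $U$ be the universal localizing invariant of $k_0$-linear dg categories that preserves filtered colimits, and let $\Mot_{k_0}$ be its target. We use the following results.
\begin{enumerate}
\item The category $\Mot_{k_0}$ is presentable, stable and symmetric monoidal. If $\mathcal A$ is smooth and proper, then $U(\mathcal A)$ is compact, and the mapping spectrum from $U(\mathcal A)$ to $U(\mathcal B)$ is the nonconnective $K$-theory of $\mathcal A^{\op}\otimes\mathcal B$ \cite{CT11, CT12, HSS17}.
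\item Every smooth and proper dg category over $k$ is the base change of a smooth and proper dg category over a finitely generated subring \cite{Toe08}.
\item Let $k_0\subset k$ be a finitely generated subring, and let $Y$ be a dualizable $\THH(k_0)$-module in cyclotomic spectra. Then $Y\otimes_{\THH(k_0)}k$ is formal. This is the formality criterion stated in the introduction of \cite{Mat20}.
\end{enumerate}
Let $\cM\subset\Mot_k$ be the localizing subcategory generated by the motives of smooth and proper dg categories. We write $\HH\colon\Mot_k\to D(k)^{BS^1}$ for the colimit-preserving extension of $\HH(-/k)$.

\begin{proposition}\label{prop:formal}
For every $W\in\cM$, the object $\HH(W)$ is formal.
\end{proposition}

\begin{proof}
Let $\mathcal T_{k_0}\subset\Mot_{k_0}$ be the thick subcategory generated by smooth and proper dg categories. By (1), $W$ is a filtered colimit of objects of $\mathcal T_k$, so we may assume that $W\in\mathcal T_k$.

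Let $k_0$ run through the finitely generated subrings of $k$. The functor $\operatorname{colim}\mathcal T_{k_0}\to\mathcal T_k$ is fully faithful by (1), since $K$-theory preserves filtered colimits. Its image contains the generators by (2). So $W$ is a retract of the base change of some $W_0\in\mathcal T_{k_0}$.

Now $\THH$ is a localizing invariant with values in $\THH(k_0)$-modules in cyclotomic spectra, and it sends smooth and proper categories to dualizable modules \cite[Section 2]{Mat20}. Dualizable modules form a thick subcategory, so $\THH(W_0)$ is dualizable. By (3), $\HH(W_0\otimes_{k_0}k)\simeq\THH(W_0)\otimes_{\THH(k_0)}k$ is formal, and hence so is its retract $\HH(W)$.
\end{proof}

\begin{construction}[The motive of a graded algebra]\label{constr:W}
Let $B$ be a dg $k$-algebra graded by an abelian group $H$, and let $T$ be a free $H$-set. Let $B\#T$ be the dg category with object set $T$ and $\Hom(s,h+s)=B_h$, with zero morphisms between different orbits. Its motive is a sum of copies of $U(B\#H)=U(\Pg(B))$. Let $H$ act diagonally on the terms of the \v{C}ech nerve $H^{\bullet+1}$ of $H\to *$, and put
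\[W(B)=\bigl|U(B\#H^{\bullet+1})\bigr|\in\Mot_k.\]
This is functorial in the pair $(H,B)$. If $U(\Pg(B))\in\cM$, then $W(B)\in\cM$.
\end{construction}

We write $C(B)$ for the cyclic bar construction over $k$, so that $C_q(B)=B^{\otimes(q+1)}$.

\begin{lemma}\label{lem:degreezero}
There is an $S^1$-equivariant equivalence $\HH(W(B))\simeq\HH(B/k)_0$, natural in $(H,B)$.
\end{lemma}

\begin{proof}
The forgetful functor $B\#T\to B$ gives a map of cyclic complexes $C(B\#T)\to C(B)_0$. A cycle of morphisms in $B\#T$ is given by a starting object and homogeneous elements whose degrees sum to zero. Hence $C_q(B\#T)=k[T]\otimes C_q(B)_0$, naturally in $T$. Since $H^{\bullet+1}$ is contractible, $|C_q(B\#H^{\bullet+1})|\to C_q(B)_0$ is an equivalence for every $q$.
\end{proof}

\section{The resolution by the nerve of the crossed module}\label{sec:nerve}

Let $E$ be any log algebra over $R=k[M]/J$. We now resolve $\HL(E)$, which is relative to $R$, by Hochschild homologies relative to $k$.

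\subsection{Cyclic coefficients}
For a $G$-graded cyclic module $N$ over the cyclic ring $C(R)$, put
\[K(N)=\bigl|C(E)\otimes_{C(R)}N\bigr|_0\in D(k)^{BS^1}.\]
The tensor product is formed levelwise. Since $C_q(E)$ is K-flat over $C_q(R)$, the functor $K$ preserves quasi-isomorphisms, colimits and finite limits. For the constant cyclic module $R$ we have $K(R)=\HL(E)$.

\begin{construction}[The resolution]\label{constr:omega}
Let $Z$ be the cyclic bar construction of $M$, so that $Z_q=M^{q+1}$. The \emph{weight} of a tuple is the sum of its entries, and $Z(m)\subset Z$ is the cyclic set of tuples of weight $m$. The \v{C}ech nerve of the weight map $Z\to M$ is
\[Z^{[n]}=\coprod_{m\in M}Z(m)^{n+1}.\]
It is a simplicial object in cyclic monoids under $Z$, where $Z$ maps in diagonally. For an ideal $I\supseteq J$, let
\[\Omega^n_I=\bigoplus_{m\notin I}k[Z(m)^{n+1}]\]
be the quotient of $k[Z^{[n]}]$ by the weights in $I$. We place weight $m$ in degree $\varphi(m)$. A tuple with an entry in $J$ has weight in $J$. Hence $\Omega_I^\bullet$ is a simplicial object in graded cyclic $C(R)$-modules, augmented to $k[M]/I$.
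\end{construction}

\begin{lemma}\label{lem:resolution}
The augmentation induces an equivalence $|K(\Omega_I^\bullet)|\simeq K(k[M]/I)$. In particular, $|K(\Omega^\bullet_J)|\simeq\HL(E)$.
\end{lemma}

\begin{proof}
For fixed $q$ and $m$, the simplicial set $Z_q(m)^{\bullet+1}$ is the \v{C}ech nerve of a nonempty set, so it is contractible.
\end{proof}

\begin{construction}[The log motive]\label{constr:motive}
Let $\delta\colon V\to V^{n+1}$ be the diagonal, and put
\[G_n=(G\oplus V^{n+1})/\{(\varphi(v),-\delta v)\mid v\in V\}.\]
The simplicial group $G_\bullet$ is the nerve of the crossed module $V\to G$, and there are exact sequences
\begin{equation}\label{eq:nerve}
0\to G\to G_n\to V^{n+1}/\delta V\to0.
\end{equation}
Let $\Sigma_n$ be the finite set of faces $\Phi\subset M^{n+1}$ with $\delta^{-1}(\Phi)\cap J=\emptyset$. For such a face, $k[\Phi]$ is an $R$-algebra via $\delta$, and $E\otimes_Rk[\Phi]$ is graded by $G_n$.

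Let $\mathcal I$ be the category of pairs $(n,\Phi)$ with $\Phi\in\Sigma_n$. A morphism $(n,\Phi)\to(n',\Phi')$ is a morphism $\theta\colon[n]\to[n']$ of $\Delta^{\op}$ whose induced map $\theta\colon M^{n+1}\to M^{n'+1}$ satisfies $\theta^{-1}(\Phi')\subset\Phi$. It induces a map of graded $R$-algebras $k[\Phi]\to k[\Phi']$. The projection $\mathcal I\to\Delta^{\op}$ is a cartesian fibration, with cartesian lifts $(n,\theta^{-1}\Phi')\to(n',\Phi')$. Right Kan extension along it is therefore computed on the fibers. We obtain a simplicial motive and its realization:
\[\WW_n(E)=\lim_{\Phi\in\Sigma_n}W(E\otimes_Rk[\Phi]),\qquad\WW(E)=|\WW_\bullet(E)|.\]
If $J=\emptyset$, then the face $M^{n+1}$ is initial and $\WW_n(E)=W(E\otimes_Rk[M^{n+1}])$.
\end{construction}

The limits are computed by the following observation. Write $\langle\mu\rangle$ for the smallest face containing an element $\mu$.

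\begin{lemma}\label{lem:faces}
Let $\Sigma$ be a set of faces of a monoid that is closed under passing to subfaces. Then $\lim_{\Phi\in\Sigma}k[\Phi]$ has the monomials $\mu$ with $\langle\mu\rangle\in\Sigma$ as a basis, and no higher homology.
\end{lemma}

\begin{proof}
In weight $\mu$, the diagram is $k$ on the faces containing $\langle\mu\rangle$ and zero elsewhere. It vanishes if $\langle\mu\rangle\notin\Sigma$. Otherwise it is right Kan extended from the object $\langle\mu\rangle$.
\end{proof}

\begin{proposition}\label{prop:compare}
If $J$ is radical, there is an equivalence $K(\Omega^\bullet_J)\simeq\HH(\WW_\bullet(E))$ of simplicial objects in $D(k)^{BS^1}$.
\end{proposition}

\begin{proof}
For $(n,\Phi)\in\mathcal I$ we have
\[C(E\otimes_Rk[\Phi])=C(E)\otimes_{C(R)}C(k[\Phi]).\]
The second factor has a basis of elements $(z_0,\dots,z_n)\in Z^{n+1}$ whose weights $(m_0,\dots,m_n)$ lie in $\Phi$. By \eqref{eq:nerve} and the inclusion $M\subset V$, only those with $m_0=\dots=m_n$ contribute to degree $0\in G_n$. They span the direct summand $\Omega^n_{I(\Phi)}$, where $I(\Phi)=M\setminus\delta^{-1}(\Phi)$. Lemma \ref{lem:degreezero} therefore gives equivalences
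\[\HH\bigl(W(E\otimes_Rk[\Phi])\bigr)\simeq K(\Omega^n_{I(\Phi)}),\]
natural on $\mathcal I$.

The quotient maps $\Omega^n_J\to\Omega^n_{I(\Phi)}$ are also natural on $\mathcal I$. Since $K$ and $\HH$ preserve finite limits, it remains to show that $\Omega^n_J\to\lim_\Phi\Omega^n_{I(\Phi)}$ is an equivalence. In weight $m$, the diagram is $k[Z(m)^{n+1}]$ tensored with the weight $\delta m$ part of the diagram in Lemma \ref{lem:faces}. Now $\langle\delta m\rangle=\langle m\rangle^{n+1}$ lies in $\Sigma_n$ if and only if $\langle m\rangle\cap J=\emptyset$. As $J$ is radical, this holds if and only if $m\notin J$.
\end{proof}

\section{Degeneration for free monoids}\label{sec:free}

We now show that the terms $\WW_n(E)$ are built from the strata of $E$. Call an $H$-graded dg algebra $B$ \emph{good} if $U(\Pg(B))\in\cM$.

\begin{lemma}\label{lem:windows}
Let $B$ be a good $H$-graded dg algebra.
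\begin{enumerate}
\item If $H\subset H'$, then $B$ is good as an $H'$-graded algebra.
\item The algebra $B[z]$, graded by $H\oplus\ZZ$ with $\deg z=(0,1)$, is good.
\item Suppose that $B$ is a graded $k[x]$-algebra and that $B/x=B\otimes_{k[x]}k$ is good. Let $B'=B\otimes_{k[x]}k[y,z]$, where $x=yz$. Grade it by $H\oplus\ZZ$, with $\deg y=(0,1)$ and $\deg z=(\deg x,-1)$. Then $B'$, $B'/y$, $B'/z$ and $B'/(y,z)$ are good.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the new category is a sum of copies of the old one. In (2) and (3), write $P_{h,j}$ for the free module such that $\Hom(P_{h,j},P_{h',j'})$ is the part of the algebra in degree $(h'-h,j'-j)$. Let $\mathcal D_{[a,b]}$ be the thick subcategory generated by the $P_{h,j}$ with $a\le j\le b$. The whole category is the filtered union of these, so it suffices to show that $U(\mathcal D_{[a,b]})\in\cM$ for $a\le0\le b$.

In (2), $\mathcal D_{[a,b]}$ has a semiorthogonal decomposition into copies of $\Pg(B)$.

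In (3), we have $B'/y=(B/x)[z]$, $B'/z=(B/x)[y]$ and $B'/(y,z)=B/x$. These are good by (1) and (2). Consider $B'$ itself. Its part in degrees $H\times\{0\}$ is $B$, so $\mathcal D_{[0,0]}=\Pg(B)$. Let $Q_h$ be the cone of $y\colon P_{h,b}\to P_{h,b+1}$. Then
\[\Hom(P_{h',j},Q_h)=(B'/y)_{(h-h',\,b+1-j)},\]
and this vanishes for $j\le b$. So $\mathcal D_{[a,b+1]}$ has a semiorthogonal decomposition into $\mathcal D_{[a,b]}$ and the thick subcategory $\mathcal Q$ generated by the $Q_h$. It also follows that
\begin{equation}\label{eq:homQ}
\Hom(Q_{h'},Q_h)\simeq\Hom(P_{h',b+1},Q_h)=(B/x)_{h-h'}.
\end{equation}
Extend scalars along $B'\to B/x$ and project to the block $j=b+1$. This functor sends the $Q_h$ to the free generators of $\Pg(B/x)$, and it induces \eqref{eq:homQ} on morphisms. Hence $\mathcal Q\simeq\Pg(B/x)$.

The same argument with $z$ in place of $y$ decomposes $\mathcal D_{[a-1,b]}$ into $\mathcal D_{[a,b]}$ and $\Pg(B/x)$. We conclude by induction on $b-a$.
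\end{proof}

\begin{theorem}\label{thm:free}
Let $M=\NN^r$, and let $J$ be radical. Suppose that $\Pg(B)$ is smooth and proper for every stratum $B$ of $E$. Then $\WW_n(E)\in\cM$ for all $n$, and $\HL(E)$ is formal.
\end{theorem}

\begin{proof}
It suffices to show that $E\otimes_Rk[\Phi]$ is good for every $\Phi\in\Sigma_n$. Indeed, $\cM$ is closed under colimits and finite limits, so it then contains $\WW_n(E)$ and $\WW(E)$. Formality follows from Lemma \ref{lem:resolution} and Propositions \ref{prop:compare} and \ref{prop:formal}.

Write $k[M^{n+1}]=k[t_{ij}]$ with $1\le i\le r$ and $0\le j\le n$, so that $\delta(t_i)=\prod_jt_{ij}$. The group $G_n$ is obtained from $G$ by freely adjoining the degrees of the $t_{ij}$, subject to the relations $\sum_j\deg t_{ij}=\deg t_i$. Put $F=\delta^{-1}(\Phi)$.

Call a graded algebra over a polynomial ring \emph{very good} if its quotient by each subset of the variables is good. The stratum $E|_F$ is very good over $k[F]$, since these quotients are strata. Suppose that $B$ is very good and that $x$ is one of the variables. Applying Lemma \ref{lem:windows}(3) to the quotients of $B$ by subsets of the other variables shows that $B\otimes_{k[x]}k[y,z]$ is very good. Splitting each variable of $k[F]$ into $n+1$ factors in this way, we find that
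\[B_1=E|_F\otimes_{k[F]}k[F^{n+1}]\]
is good. It is graded by the subgroup of $G_n$ generated by $G$ and the $\deg t_{ij}$ with $t_i\in k[F]$.

The algebra $E\otimes_Rk[\Phi]$ is a polynomial ring over $B_1$ on the remaining variables $t_{ij}$ of $k[\Phi]$. For each $t_i\notin k[F]$, at least one of $t_{i0},\dots,t_{in}$ is absent from $k[\Phi]$. So the degrees of the remaining variables are linearly independent modulo the grading group of $B_1$. Parts (2) and (1) of Lemma \ref{lem:windows} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:motive}]
The first statement is Lemma \ref{lem:resolution} together with Proposition \ref{prop:compare}. The second follows from Proposition \ref{prop:strata} and Theorem \ref{thm:free}.
\end{proof}

\section{Degeneration for toric monoids}\label{sec:toric}

Theorem \ref{thm:deg} is reduced to the free case by a toric resolution. We refer to \cite{CLS11} for the toric geometry used below.

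\begin{construction}[Subdivision]\label{constr:subdiv}
Let $M$ be toric and $J$ radical. Choose a smooth subdivision of the cone $\sigma=\Hom(M,\mathbb R_{\ge0})$, with $r$ rays, and let $Y\to\Spec k[M]$ be the resulting resolution. The primitive ray generators give injections $V\to\ZZ^r$ and $M\to\NN^r$. By the Cox construction, $Y$ is the quotient of an open subset $\widetilde Y\subset\mathbb A^r$ by a free action of the group dual to $\ZZ^r/V$.

Let $J'\subset\NN^r$ be the radical of the ideal generated by $J$. Put $R'=k[\NN^r]/J'$ and $G'=(G\oplus\ZZ^r)/V$. Let $\Gamma$ be the \v{C}ech dg algebra of the structure sheaf of $\widetilde Y\cap\Spec R'$ for the standard cover. It is a $\ZZ^r$-graded K-flat $R'$-algebra, and $\Gamma\otimes_{R'}\Gamma\simeq\Gamma$. Then $E'=E\otimes_R\Gamma$ is a $G'$-graded log algebra over $R'$.

For a cone $\tau$ of the subdivision, let $Y_\tau\subset Y$ be the orbit closure and put $F_\tau=M\cap\tau^\perp$. Let $F'_\tau\subset\NN^r$ be the face spanned by the rays not in $\tau$. It avoids $J'$ if and only if $F_\tau$ avoids $J$. The nonzero strata of $\Gamma$ are the $\Gamma|_{F'_\tau}$. Their graded modules are the torus-equivariant complexes on $Y_\tau$, and their twists are equivariant line bundles $\cO(a)$ with $a\in\ZZ^r$.
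\end{construction}

\begin{lemma}\label{lem:dubois}
The unit maps $R$ quasi-isomorphically to the part of $\Gamma$ with weights in $V$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:faces}, $\Gamma$ is the limit of its strata. So the part in question is the limit of $R\Gamma(Y_\tau,\cO)$ over the cones $\tau$ with $F_\tau\cap J=\emptyset$. The fan of $Y_\tau$ has convex support, so Demazure vanishing gives $R\Gamma(Y_\tau,\cO)=k[F_\tau]$.

The limit therefore vanishes in weights outside $M$. In weight $m\in M$, it is the cohomology of the poset of cones $\tau\subset m^\perp$ with $F_\tau\cap J=\emptyset$. This poset is closed upwards among the cones in $m^\perp$. So its nerve is homotopy equivalent to the union of the relative interiors of its members, which is
\[\{\xi\in\sigma\mid\xi(m)=0\text{ and }\xi(j)>0\text{ for all }j\in J\}.\]
This set is convex. Since $J$ is radical, it is nonempty exactly when $m\notin J$.
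\end{proof}

\begin{proposition}\label{prop:subdiv}
There is an $S^1$-equivariant equivalence $\HL(E)\simeq\HL(E')$. If $E$ is log smooth, proper and tame, then so is $E'$.
\end{proposition}

\begin{proof}
The $q$th term of the cyclic bar construction of $E'$ over $R'$ is
\[E^{\otimes_R(q+1)}\otimes_R\Gamma^{\otimes_{R'}(q+1)}\simeq E^{\otimes_R(q+1)}\otimes_R\Gamma.\]
Since $G'/G=\ZZ^r/V$, only the weights of $\Gamma$ in $V$ contribute to degree zero. By Lemma \ref{lem:dubois}, the natural map of cyclic bar constructions is thus a levelwise equivalence in degree zero.

The bimodule $E'$ is the extension of scalars of the bimodule $E$, because $\Gamma\otimes_{R'}\Gamma^{\op}\simeq\Gamma$. So $E'$ is log smooth.

The scheme $Y_\tau$ is proper over $\Spec k[F_\tau]$. Hence each $R\Gamma(Y_\tau,\cO(a))$ has finitely generated total cohomology over $R$, and $E'$ is proper by Lemma \ref{lem:finite}(2).

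For tameness, fix a stratum $B'=E|_{F_\tau}\otimes_{k[F_\tau]}\Gamma|_{F'_\tau}$. Since $Y_\tau$ is smooth, its diagonal is an equivariant perfect complex. So it lies in $\langle\bigoplus_{a,b\in S}\cO(a)\boxtimes\cO(b)\rangle_N$ for some finite set $S\subset\ZZ^r$ and some $N$. Using it as an integral kernel gives, for every $c\in\ZZ^r$,
\[\cO(c)\in\Bigl\langle\bigoplus_{a,b\in S}R\Gamma(Y_\tau,\cO(c+a))\otimes_k\cO(b)\Bigr\rangle_N.\]
Each complex of sections is a sum of shifted characters $v\in V$. So $\cO(c)$ is built with at most $N-1$ cones from sums of shifts of the $\cO(b+v)$, where $b\in S$ and $v\in V$.

Now tensor with $E|_{F_\tau}$. It follows that every twist of $B'$ is built with at most $N-1$ cones from sums of shifts of the $B'(b+g)$, where $b\in S$ and $g\in G$. As $E$ is tame, the $B'(g)$ with $g\in G$ are built from finitely many of them with a bounded number of cones. Hence $E'$ is tame.
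\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:deg}]
The homology of $\HL(E)$ is finite-dimensional by Lemma \ref{lem:finite}. By Proposition \ref{prop:subdiv} we may assume that $M$ is free. Then $\HL(E)$ is formal by Proposition \ref{prop:strata} and Theorem \ref{thm:free}.
\end{proof}

\section{Semistable families}\label{sec:families}

The resolution of Section \ref{sec:nerve} also exists when $J$ is not radical. We use it to lift periodic classes along nilpotent thickenings. In this section $M=\NN^r$, and $I$ is the radical of $J$.

\begin{lemma}\label{lem:nil}
For every $n$, the map $K(\Omega^n_J)^{tS^1}\to K(\Omega^n_I)^{tS^1}$ is an equivalence.
\end{lemma}

\begin{proof}
A graded prime filtration gives ideals $J=J_0\subset J_1\subset\dots\subset J_l=I$ such that each $J_i\setminus J_{i-1}$ has the form $m+F$, for an element $m$ and a face $F$. Some multiple of $m$ lies in $J$, so $m\notin F$. Write $m=m'+f$, where $f\in F$ and $m'\neq0$ lies in the complementary face.

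The kernel of $\Omega^n_{J_{i-1}}\to\Omega^n_{J_i}$ consists of the weights in $m+F$. Tuples whose weight is not in $F$ act on it by zero. It is therefore isomorphic to
\[k[Z(m')^{n+1}]\otimes_kN,\qquad N=\bigoplus_{f'\in f+F}k[Z(f')^{n+1}],\]
where $C(R)$ acts on the factor $N$ through $C(k[F])$. So its image under $K$ has $k[\,|Z(m')|\,]$ as a tensor factor in $D(k)^{BS^1}$.

The space $|Z(m')|$ is the product of the realizations of the weight $m'_i$ parts of the cyclic bar construction of $\NN$. For $a>0$, the weight $a$ part is equivariantly equivalent to $S^1/C_a$, and $k[S^1/C_a]\simeq k[S^1]$ in characteristic zero. Since $m'\neq0$, the image of the kernel under $K$ has a tensor factor $k[S^1]$. It is thus induced, and its Tate construction vanishes.
\end{proof}

\begin{proposition}\label{prop:lift}
Suppose that $\overline E=E\otimes_Rk[M]/I$ is log smooth, proper and tame. Then the map $\pi_*\HL(E)^{tS^1}\to\pi_*\HL(\overline E)^{tS^1}$ is surjective.
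\end{proposition}

\begin{proof}
The functor $K$ takes the same values on $\Omega^\bullet_I$ whether it is formed with $E$ or with $\overline E$. Let $S_p\to\overline S_p$ be the map of $p$-skeleta induced by $K(\Omega_J^\bullet)\to K(\Omega_I^\bullet)$. By Lemma \ref{lem:resolution}, its colimit over $p$ is $\HL(E)\to\HL(\overline E)$.

Skeleta are finite colimits, so $S_p^{tS^1}\simeq\overline S_p^{\,tS^1}$ by Lemma \ref{lem:nil}. By Propositions \ref{prop:compare} and \ref{prop:strata} and Theorem \ref{thm:free}, $\overline S_p$ is the Hochschild homology of an object of $\cM$. It is therefore formal by Proposition \ref{prop:formal}.

Choose $p$ so large that a basis of the finite-dimensional space $\HL_*(\overline E)$ comes from $\pi_*\overline S_p$, and lift these classes to $\pi_*\overline S_p^{\,hS^1}$. Their images trivialize the action on $\HL(\overline E)$, so they give a basis of $\pi_*\HL(\overline E)^{tS^1}$ over $k[u^{\pm1}]$. This basis comes from $\overline S_p^{\,tS^1}\simeq S_p^{tS^1}$, and hence from $\HL(E)^{tS^1}$.
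\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:family}]
Put $L=\HL(E)$. It is a perfect $\Lambda$-module by Lemma \ref{lem:finite}(1), and its formation commutes with base change in $\Lambda$. The closed fiber $\overline E=E\otimes_\Lambda k$ is log smooth by base change. The monomials $x_j$ are squarefree, so they generate a radical ideal of $M$. Hence $\overline L=L\otimes_\Lambda k=\HL(\overline E)$ is formal by Theorem \ref{thm:deg}.

Suppose first that $\Lambda$ is artinian, of length $\ell$. Then $R_\Lambda=k[M]/J$ for an ideal $J$ with radical $(x_1,\dots,x_s)$. By Proposition \ref{prop:lift}, a homogeneous basis of $\pi_*\overline L^{\,tS^1}$ over $k[u^{\pm1}]$ lifts to classes $b_i\in\pi_{d_i}L^{tS^1}$. For a $\Lambda$-module $N$ of finite length, multiplication by these classes gives a natural map
\[\bigoplus_iN^{tS^1}[d_i]\longrightarrow(L\otimes_\Lambda N)^{tS^1}.\]
It is an equivalence for $N=k$, and hence for $N=\Lambda$ by induction on the length. In the notation of \eqref{eq:count}, we obtain
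\[\ell\,h(\overline L)=\ell\,\tau(\overline L)=\tau(L)\le h(L)\le\ell\,h(\overline L).\]
The last inequality holds because a minimal free model of $L$ has total rank $h(\overline L)$. So both inequalities are equalities. The second says that the minimal model has zero differential, so that $\pi_*L$ is free. The first says that $\pi_*L^{hS^1}\to\pi_*L$ is surjective. Lifts of a $\Lambda$-basis then trivialize the action.

In general, apply this to the quotients $\Lambda/\mathfrak m^N$, where $\mathfrak m$ is the maximal ideal. The differential of a minimal model of $L$ vanishes modulo every $\mathfrak m^N$, so it is zero and $\pi_*L$ is free. By naturality and induction on the page, the differentials of the homotopy fixed point spectral sequence of $L$ also vanish modulo every $\mathfrak m^N$, so they are zero. Since $L$ is bounded, a basis of $\pi_*L$ lifts to $\pi_*L^{hS^1}$.
\end{proof}

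\begin{proof}[Proof of Corollary \ref{cor:numbers}]
We have $R_\Lambda[1/x]=k((x))[t_1^{\pm1},\dots,t_{r-1}^{\pm1}]$, and the degrees of $t_1,\dots,t_{r-1}$ form a basis of $G$. Taking degree zero parts is therefore a symmetric monoidal equivalence from graded $R_\Lambda[1/x]$-modules to $k((x))$-modules. It sends $E[1/x]$ to $A_\eta$. Hence $A_\eta$ is smooth and proper, and $\HL(E)[1/x]\simeq\HH(A_\eta/k((x)))$. By Theorem \ref{thm:family}, both dimensions in the statement equal the rank of $\HL_i(E)$.
\end{proof}

\end{document}
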